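# The hydrodynamic limit of chip-firing, with and without mode-locking

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chip-firing on $\mathbb Z^d$ is an abelian network that never halts when the density of chips is high. It becomes a dynamical system once an update rule is chosen. We prove a hydrodynamic limit for parallel, sequential and asynchronous update, in every dimension, from any mixing random configuration with $d$ finite moments: the rescaled odometer converges to the solution of a deterministic equation $\partial_tu=F(D^2u)$. For asynchronous update we show that $F$ is strictly increasing wherever it is positive.

If the initial configuration is equidistributed in the sandpile group, then the limit is a nonlinear diffusion $\partial_t\rho=\Delta f(\rho)$, where $f$ is the firing rate on a large torus. The critical density is the same for all three rules, but under asynchronous update $f$ has no stair at any positive height. For these ensembles this answers a question of Chan and Levine: mode-locking is an artifact of the update rule.

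## 1. Introduction

*Chip-firing*, or the abelian sandpile, is the abelian network in which a vertex holding at least as many chips as it has neighbors may *fire*, passing one chip to each of them.

### 1.1. Background

When chip-firing halts, the outcome does not depend on the order of firings [Dha90, BLS91]. On $\mathbb Z^d$ this outcome has a scaling limit governed by an elliptic equation. This was proved by Pegden and Smart [PS13] for chips started at one site, and by Bou-Rabee [BR21] for random backgrounds.

Chan and Levine [CL22] developed the theory of abelian networks that do not halt. The motion of such a network depends on an update rule, and they list three: parallel, sequential and asynchronous. For parallel update on a torus, Bagnoli et al. [BCFV03] found numerically that the firing rate is a staircase function of the density. This *mode-locking* has been proved for complete graphs [Lev11] and dense random graphs [KLT25]. Wang and Lannan [WL26] recently established the stair at height $1/2$ on every finite connected simple graph. Chan and Levine ask [CL22, §1.3] whether mode-locking belongs to the network or only to the parallel rule.

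Behind this question lies a more basic one: what is the macroscopic law of motion of a sandpile that does not halt? A nonlinear diffusion was proposed in [CCGS90], and derived for a class of reversible one-dimensional models in [CGST93]. We know of no derivation for the sandpile itself when $d\ge2$. The usual methods for particle systems require explicit invariant measures and finitely many conserved quantities, and neither is available here.

### 1.2. The hydrodynamic limit

Write $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. Fix a *background* $\sigma:\mathbb Z^d\to\mathbb Z$. A *height* $u:\mathbb Z^d\to\mathbb Z$ determines the chip configuration
$$\eta^u=\sigma+\Delta u .$$
Firing $x$ raises $u(x)$ by one. The site $x$ is *unstable* if $\eta^u(x)\ge2d$.

Each site has a clock. When the clock rings, the site fires once if it was unstable just before. We consider the following update rules.

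- *Parallel:* every clock rings at the integer times.
- *Sequential:* $x$ rings at the times $\theta(x)+\mathbb Z$, where $\theta:\mathbb Z^d\to[0,1)$ is periodic.
- *Asynchronous:* the clocks are independent Poisson processes of rate one, independent of $\sigma$.

The background is random, and we assume throughout:

**(H)** $\sigma$ is stationary and mixing under translations, and $\mathbb E|\sigma(0)|^d<\infty$.

Constant backgrounds and i.i.d. Poisson backgrounds are examples. We write $\zeta=\mathbb E\sigma(0)$. For symmetric matrices, $A<A'$ means that $A'-A$ is positive definite.

**Theorem 1.1.** *For each background law and each update rule there is a deterministic nondecreasing function $F$, from symmetric $d\times d$ matrices to $[0,1]$, with the following property. Let $\Omega\subset\mathbb R^d$ be bounded, open and convex, and let $g:\mathbb R^d\to\mathbb R$ be continuous. Let $u_N$ start from $\lfloor N^2g(x/N)\rfloor$, with only the sites of $N\Omega$ allowed to fire. Then for every $T>0$,*
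$$\sup_{x\in N\Omega\cap\mathbb Z^d,\ 0\le t\le TN^2}\big|N^{-2}u_N(x,t)-u(x/N,t/N^2)\big|\longrightarrow0$$
*in probability, where $u$ is the unique viscosity solution of*
$$\partial_tu=F(D^2u)\ \text{ in }\Omega\times(0,\infty),\qquad u=g\ \text{ on the parabolic boundary.}\tag{1.1}$$

Theorem 1.1 is proved in §4. When $g=0$, the height $u_N$ is the usual odometer with sinks outside $N\Omega$. Summation by parts shows that the density of chips converges to $\zeta+\Delta u$ in the sense of distributions.

### 1.3. Asynchronous update does not lock

In the language of (1.1), mode-locking means that $F$ takes a constant positive value on an open set.

**Theorem 1.2.** *Under asynchronous update, $F<1$ everywhere, and $F(A)<F(A')$ whenever $A<A'$ and $F(A')>0$.*

Theorem 1.2 is proved in §5. It holds for every background satisfying (H).

### 1.4. Equidistributed backgrounds

For a box $B$, let $\Delta_B$ be the Laplacian on $B$ with zero boundary values. Call $\sigma$ *equidistributed* if, for every box $B$, the restriction $\sigma|_B$ is uniformly distributed in the sandpile group $\mathbb Z^B/\Delta_B\mathbb Z^B$. In §6 we check that the following backgrounds qualify.

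- The *random phase* background $\sigma=\lfloor\zeta+\frac12+\Delta\beta\rfloor$, where the $\beta(x)$ are independent and uniform on $[0,1)$. This is the charge-density-wave automaton studied in [NM94].
- Any i.i.d. background with $\mathbb Ee^{2\pi it\sigma(0)}=0$ for $\frac1{4d}\le|t|\le\frac12$.

Equidistribution is preserved by adding independent chips, for example Poisson ones.

**Theorem 1.3.** *There is a nondecreasing, left-continuous function $f:\mathbb R\to[0,1]$, depending only on $d$ and the update rule, such that every equidistributed background satisfying (H) has*
$$F(A)=f(\zeta+\operatorname{tr}A).$$

So (1.1) becomes $\partial_tu=f(\rho)$ with $\rho=\zeta+\Delta u$. This is the nonlinear diffusion $\partial_t\rho=\Delta f(\rho)$, written for its potential $u$.

### 1.5. Example: the firing rate on a torus

Let $V=\mathbb Z_n^d$. For sequential update, take $n$ to be a multiple of the period of $\theta$. The *firing rate* of a configuration on $V$ is $\lim_{t\to\infty}u(x,t)/t$. The sandpile group $\mathbb Z^V/(\Delta\mathbb Z^V+\mathbb Z\delta_0)$ is isomorphic to the torsion group of [CL22].

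**Theorem 1.4.** *Let $\sigma_n$ be a random configuration on $\mathbb Z_n^d$ whose image in the sandpile group is uniform, and whose density tends to $\zeta$ in probability. If $f$ is continuous at $\zeta$, then the firing rate of $\sigma_n$ tends to $f(\zeta)$ in probability. Moreover:*

1. *There is $\zeta_c\in[d,2d-1]$, the same for all update rules, such that $f(\zeta)>0$ exactly when $\zeta>\zeta_c$. The functions $f$ for any two rules agree up to constant factors.*
2. *For parallel update, $f=1/2$ on $(2d-1,2d)$.*
3. *For asynchronous update, $f$ is strictly increasing on $[\zeta_c,\infty)$.*

Theorems 1.3 and 1.4 are proved in §6. Part 2 follows from [WL26] and is included for contrast. The simulations of [BCFV03] use independently placed chips, which are not exactly equidistributed. Theorems 1.1 and 1.2 cover the Poisson background on $\mathbb Z^d$, but Theorems 1.3 and 1.4 do not; see §7.2.

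### 1.6. Proof ideas

Our basic tool is the comparison principle for heights, a dynamic form of the least action principle (compare Middleton's no-passing rule [Mid92]).

To identify $F$ we use the obstacle method of Caffarelli, Souganidis and Wang [CSW05]. It was adapted to parabolic equations by Lin [Lin15] and to the stabilized sandpile in [BR21]. The passage to the limit uses the half-relaxed limits of [BP88]. The main new difficulty is that under asynchronous update the piles are unbounded, and we control no moment of them beyond the first. We get around this by noting that a site with a large pile fires at rate one, faster than any obstacle we need.

For Theorem 1.2 we run two solutions whose difference is macroscopically convex. For most integer slopes, the supporting plane of the difference touches it on a bounded set. Random clocks occasionally perform Dhar's burning test [Dha90] on that set, which lifts the plane. So the two solutions must separate at a linear rate.

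### 1.7. Summary of notation

| Symbol | Meaning |
|---|---|
| $B_N$ | the box $\{x\in\mathbb Z^d:\lVert x\rVert_\infty<N\}$ |
| $\partial B$, $\overline B$ | the outer boundary of $B$, and $B\cup\partial B$ |
| $Q_N$ | the cylinder $B_N\times[0,N^2]$ |
| $\nu_x(I)$ | the number of rings at $x$ in the time interval $I$ |
| w.h.p. | with probability tending to one as $N\to\infty$ |
| $o(N^2)$ | a quantity which, divided by $N^2$, tends to zero in probability |
| $c$, $C$ | positive constants, independent of $N$ and $\delta$ |

## 2. Preliminaries

This section collects the comparison principle and two probabilistic estimates.

### 2.1. Comparison

The *parabolic boundary* of a cylinder $Q=B\times[t_0,t_1]$ is $(\partial B\times[t_0,t_1])\cup(B\times\{t_0\})$. Heights are always integer-valued, right-continuous and nondecreasing in time.

A height is a *solution* in $Q$ if it follows the update rule at each site of $B$. It is a *supersolution* if it jumps at $x\in B$ at least whenever $x$ rings while unstable. Both notions are preserved by adding an *integer affine function* $\ell(x)=p\cdot x+k$, with $p\in\mathbb Z^d$ and $k\in\mathbb Z$.

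**Lemma 2.1 (Comparison).** *If $u$ is a solution and $v$ is a supersolution in $Q$, and $u\le v$ on the parabolic boundary, then $u\le v$ in $Q$.*

*Proof.* Consider a first violation, at $(x,t)$. Just before it, $u\le v$ on $\overline B$, with equality at $x$. So $\eta^v(x)\ge\eta^u(x)\ge2d$, and $v(x)$ also jumps at time $t$. This is a contradiction. ∎

### 2.2. Clocks

**Lemma 2.2.**

1. *For each fixed $C$, w.h.p. $|\nu_x(I)-|I||\le N^{3/2}$ for all $x\in B_{CN}$ and all intervals $I\subset[-CN^2,CN^2]$.*
2. *For each $b\in(0,1)$ there is $K$ such that, for every $\delta>0$, w.h.p. the following holds. For every nearest-neighbor path $x_0,\dots,x_{k-1}$ in $B_{2N}$ with $k\le\delta N^2$, and all times $N^2\ge t_0\ge\dots\ge t_k\ge-N^2$,*
$$\sum_{j<k}\nu_{x_j}\big((t_{j+1},t_j)\big)\ge b(t_0-t_k)-K\delta N^2 .$$

*Proof.* Both parts are immediate for parallel and sequential update. For Poisson clocks, part 1 follows from a Chernoff bound and a union bound.

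For part 2, put $J=\delta N^2$ and $n_j=\lfloor t_j\rfloor$. The $j$th interval contains $(n_{j+1}+1,n_j)$, of length $m_j=(n_j-n_{j+1}-1)^+$. Let $\Lambda=\sum_jm_j$, so $\Lambda\ge t_0-t_k-k-1$. For a fixed path and fixed integers $n_j$, the number of rings in these disjoint intervals is Poisson with mean $\Lambda$.

Choose $\lambda>0$ with $c:=1-e^{-\lambda}-\lambda b>0$. The probability of at most $b\Lambda-K'J$ rings is at most $e^{-\lambda K'J-c\Lambda}$. Summing over $k$, the path and the $n_j$ gives at most $CN^{d+2}JC^Je^{-\lambda K'J}$. This tends to zero if $K'$ is large. Take $K=K'+2$. ∎

### 2.3. Potentials

Let $X$ be simple random walk and $\tau$ its exit time from $B_N$. For $\gamma:B_N\to[0,\infty)$, let $\|\gamma\|$ be the $d$th root of the average of $\gamma^d$.

**Lemma 2.3.**

1. *For $x\in B_N$ and $J\ge1$,*
$$\mathbb E_x\sum_{j<J\wedge\tau}\gamma(X_j)\le C\sqrt J\,N\|\gamma\|,\qquad\mathbb E_x\sum_{j<\tau}\gamma(X_j)\le CN^2\|\gamma\| .$$
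2. *The function $\Delta_{B_N}^{-1}(\sigma-\zeta)$ is uniformly $o(N^2)$.*

*Proof.* 1. The law of $X_j$ is pointwise at most $C(j+1)^{-d/2}$. By Hölder's inequality, the $j$th term is at most $C(j+1)^{-1/2}N\|\gamma\|$. This gives the first bound. The second follows, because the walk exits within $N^2$ steps with probability at least $c$ from any start.

2. Fix $\varepsilon>0$. By the mean ergodic theorem for the walk operator, $\sigma-\zeta=\Delta\phi+r$, where $\phi$ and $r$ are stationary with finite $d$th moments and $\mathbb E|r(0)|^d\le\varepsilon^d$. By the maximum principle, $|\Delta_{B_N}^{-1}\Delta\phi|\le2\max_{\overline B_N}|\phi|=o(N^2)$. By part 1, the maximum of $|\Delta_{B_N}^{-1}r|$ has mean at most $C\varepsilon N^2$. ∎

## 3. Barriers

In this section we compare solutions with moving paraboloids. Given a symmetric matrix $A$ and $a\ge0$, put
$$P(x,t)=\tfrac12x\cdot Ax+at,\qquad\psi=\lfloor P\rfloor .$$
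Let $U_N$ be the solution in $Q_N$ that equals $\psi$ on the parabolic boundary.

**Definition 3.1 (Barrier).** The pair $(A,a)$ is a *lower barrier* if $U_N\ge P-o(N^2)$ uniformly on $Q_N$. It is an *upper barrier* if $U_N\le P+o(N^2)$ uniformly on $Q_N$.

Every pair $(A,0)$ is a lower barrier. By Lemma 2.2(1), every pair with $a\ge1$ is an upper barrier. The main result of the section covers the speeds in between.

**Proposition 3.2.** *If $A$ and $a\in(0,1)$ are rational, then $(A,a)$ is a lower barrier or an upper barrier.*

Fix such a pair for the rest of the section. Constants may depend on it.

### 3.1. The obstacle problem

For a cylinder $Q$, let $w_Q$ equal $\psi$ on the parabolic boundary, and evolve inside by
$$w_Q(x,t)=\max\big\{\psi(x,t),\ w_Q(x,t-)+\mathbf 1\{x\text{ rings at }t\text{ while unstable}\}\big\}.$$
Call $(x,t)$ a *push* if the first term is strictly larger. Pushes occur only at jumps of $\psi$, and $w_Q=\psi$ at $x$ both just before and just after a push.

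The proof of Lemma 2.1 shows that $w_Q$ is the least supersolution in $Q$ lying above $\psi$. Hence $w_Q\le w_{Q'}$ when $Q\subset Q'$. It follows that a push of $w_{Q'}$ in $Q$, off the parabolic boundary, is also a push of $w_Q$.

The pile $\eta^{w_Q}(x)$ decreases only when $x$ fires or is pushed. After a firing it is nonnegative. After a push, and at the initial time, it is at least $\sigma(x)+\Delta\psi(x)$. Therefore
$$\eta^{w_Q}(x,t)\ge\min\{0,\ \sigma(x)+\operatorname{tr}A-2d\}.\tag{3.1}$$

Let $\mathcal P$ be the set of points $(x,t)$ that are pushes in $(x+B_r)\times[t-r,t]$ for every $r$. Choose $m$ so that the law of the clocks is invariant under $m\mathbb Z^{d+1}$, and so that translating $P$ by a vector of $m\mathbb Z^{d+1}$ changes it by an integer affine function. By (H), the set $\mathcal P$ is stationary and ergodic under $m\mathbb Z^{d+1}$. So it is either almost surely empty or almost surely nonempty. Proposition 3.2 follows from the next two lemmas.

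### 3.2. Few pushes

**Lemma 3.3.** *If $\mathcal P$ is almost surely empty, then $(A,a)$ is a lower barrier.*

*Proof.* Write $U=U_N$, $w=w_{Q_N}$ and $z=w-U$. Since $w\ge\psi$, it suffices to show that $\max z=o(N^2)$. Fix $\delta>0$. Suppose that $\max z>4\delta N^2$ and that the event of Lemma 2.2(1) holds.

Consider the integer affine functions $\ell=p\cdot x+k$ with $\|p\|_1\le\delta N$ and $2\delta N^2\le k\le3\delta N^2$. There are at least $c\delta^{d+1}N^{d+2}$ of them, and each takes values in $[\delta N^2,4\delta N^2]$ on $\overline B_N$. For each $\ell$, let $t$ be the first time at which $z>\ell$ somewhere, and let $x$ be such a site.

At time $t-$, the function $z-\ell$ has its maximum value $0$ at $x$, so $\eta^U(x)\ge\eta^w(x)$. If $x$ fired in $w$ at time $t$, it would also fire in $U$. Hence $(x,t)$ is a push.

We now bound the number of functions $\ell$ that give the same $(x,t)$. Each is determined by its slope, and $p_i$ lies between the two one-sided differences of $z(\cdot,t-)$ at $x$ in direction $i$. So there are at most $(1-\Delta z(x,t-))^d$ of them. By (3.1),
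$$-\Delta z(x,t-)\le\eta^U(x,t-)+|\sigma(x)|+C .$$

To bound $\eta^U(x,t-)$, let $s$ be the last time before $t$ at which $x$ rings while stable in $U$. Put $s=0$ if there is no such time. Every ring of $x$ in $(s,t)$ is a firing in $U$. Also $w(x,t)=\psi(x,t)$ and $w(x,s)\ge\psi(x,s)$. Hence
$$z(x,t)-z(x,s)\le a(t-s)+1-\nu_x((s,t)).\tag{3.2}$$
If $s=0$, this gives $z(x,t)\le1+N^{3/2}$, contradicting $z(x,t)>\delta N^2$. So $s>0$. The left side of (3.2) is positive by the choice of $t$, and therefore
$$t-s\le D:=\sup\{h\ge0:\nu_x((t-h,t))\le ah+1\}.$$
The site $x$ was stable at time $s-$. Since then, each neighbor $y$ has risen by at most $\nu_y([t-D,t))+D+1$, where the last two terms allow for $y\in\partial B_N$. So the number of functions $\ell$ giving $(x,t)$ is at most
$$Y(x,t):=C\Big(1+|\sigma(x)|+D+\sum_{y\sim x}\nu_y([t-D,t))\Big)^d .$$

We conclude that $\sum_{\text{pushes}}Y\ge c\delta^{d+1}N^{d+2}$. On the other hand, since $a<1$, the variable $D$ has an exponential tail. So by (H) the variables $Y(x,t)$ are uniformly integrable as $(x,t)$ ranges over the jump points of $\psi$. There are $O(N^{d+2})$ such points in $Q_N$. Since $\mathcal P$ is empty, the probability that one of them is a push tends to zero with its distance from the parabolic boundary, uniformly by periodicity. Thus $N^{-d-2}\,\mathbb E\sum_{\text{pushes}}Y\to0$, and Markov's inequality completes the proof. ∎

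### 3.3. Many pushes

**Lemma 3.4.** *If $\mathcal P$ is almost surely nonempty, then $(A,a)$ is an upper barrier.*

*Proof.* Let $w$ be the obstacle solution in $B_{2N}\times[-N^2,N^2]$, and put $\xi=w-P$. By Lemma 2.1 we have $U_N\le w$. So it suffices to show that, for each small $\delta>0$, w.h.p. $\xi\le C\sqrt\delta N^2$ on $Q_N$.

Put $\gamma=|\sigma|+|\operatorname{tr}A|+2d$ and $b=(1+a)/2$. We may assume the following, each of which holds w.h.p.

- The conclusions of Lemma 2.2 hold.
- The average of $\gamma^d$ over $B_{2N}$ is at most $C$.
- For each $(x,t)\in Q_N$ there is $(x_0,t_0)\in\mathcal P$ with $|x-x_0|\le\delta N$ and $t-\delta N^2\le t_0\le t$.

The last two come from ergodicity. By Lemma 2.2(1), on $\overline B_{2N}\times[-N^2,N^2]$ we have
$$-1\le\xi\le3N^2,\qquad|\xi(y,t)-\xi(y,s)|\le|t-s|+2N^{3/2}.\tag{3.3}$$
Let $J=\lfloor\delta N^2\rfloor$, and let $X$ be simple random walk stopped on leaving $B_{2N}$. By Lemma 2.3(1), the expected sum of $\gamma$ over its first $J+1$ steps before stopping is at most $C\sqrt\delta N^2$.

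*Step 1: a bound by averages.* By (3.1), $\Delta\xi\ge-\gamma$ on $B_{2N}$. So for $J'\in\{J,J+1\}$,
$$\xi(x,t)\le\mathbb E_x\,\xi(X_{J'},t)+C\sqrt\delta N^2 .\tag{3.4}$$

*Step 2: the average around a push is small.* Start $X$ at $x_0$, where $(x_0,t_0)$ is a push with $t_0\ge-N^2/2$. Put $T_0=t_0$. Let $T_{j+1}$ be the last time strictly before $T_j$ at which $X_j$ rings while stable, or $-N^2$ if there is none. Note that $T_{j+1}$ is determined by $X_0,\dots,X_j$. Let $\tau$ be the first $j$ such that $j=J$, or $X_j\notin B_{2N}$, or $T_j=-N^2$.

Put $M_j=\xi(X_j,T_j-)$, reading the left limit at $-N^2$ as the initial value. Then $M_0\le0$. For $j<\tau$, let $R_j=\nu_{X_j}((T_{j+1},T_j))$. All these rings are firings, so
$$\xi(X_j,T_{j+1}-)\le M_j-R_j+a(T_j-T_{j+1}).$$
At time $T_{j+1}-$ we have $\Delta\xi(X_j)\le\gamma(X_j)$, because either $X_j$ is stable or $w=\psi$. Hence
$$\mathbb E[M_{j+1}\mid X_0,\dots,X_j]\le M_j-R_j+a(T_j-T_{j+1})+\gamma(X_j).$$
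Summing over $j<\tau$ and applying Lemma 2.2(2) gives
$$\mathbb EM_\tau+(b-a)\,\mathbb E(t_0-T_\tau)\le C\sqrt\delta N^2 .$$
Since $M_\tau\ge-1$, both expectations are at most $C\sqrt\delta N^2$.

If $T_\tau>-N^2$, then $X_\tau=X_J$. If $T_\tau=-N^2$, then $t_0-T_\tau\ge N^2/2$. In either case (3.3) gives
$$\xi(X_J,t_0)\le M_\tau+6(t_0-T_\tau)+3N^{3/2}.$$
Therefore
$$\mathbb E_{x_0}\,\xi(X_J,t_0)\le C\sqrt\delta N^2 .\tag{3.5}$$

*Step 3: conclusion.* Given $(x,t)\in Q_N$, take $(x_0,t_0)$ as in the third assumption. Choose $J'\in\{J,J+1\}$ so that the parities match. The law of $X_{J'}$ from $x$ and the law of $X_J$ from $x_0$ are then within $C\sqrt\delta$ in total variation. Indeed, the unstopped laws are within $C\delta N/\sqrt J$, and each walk is stopped with probability at most $C\delta$. Now (3.3), (3.4) and (3.5) give $\xi(x,t)\le C\sqrt\delta N^2$. ∎

## 4. The hydrodynamic limit

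In this section we construct $F$ and prove Theorem 1.1.

**Definition 4.1 (Effective firing rate).**
$$F(A):=\sup\{a\in[0,1):(A',a)\text{ is a lower barrier for some }A'<A\}.$$

The function $F$ is nondecreasing and lower semicontinuous. Its upper semicontinuous envelope is $F^+(A)=\inf_{\varepsilon>0}F(A+\varepsilon I)$.

We use the standard notion of viscosity solution for a discontinuous operator. An upper semicontinuous function is a *viscosity subsolution* if $\partial_t\varphi\le F^+(D^2\varphi)$ wherever a smooth $\varphi$ touches it from above. A lower semicontinuous function is a *viscosity supersolution* if $\partial_t\varphi\ge F(D^2\varphi)$ wherever a smooth $\varphi$ touches it from below. A *viscosity solution* is both.

Given solutions $u_N$, let $\overline u(y,s)$ and $\underline u(y,s)$ be the limsup and liminf of $N^{-2}u_N(x,t)$ as $N\to\infty$ and $(x/N,t/N^2)\to(y,s)$.

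**Lemma 4.2.** *Let $u_N$ be solutions on the rescalings of a fixed open subset of $\mathbb R^{d+1}$. Every sequence of values of $N$ has a subsequence along which, almost surely, $\overline u$ is a viscosity subsolution and $\underline u$ is a viscosity supersolution, provided they are locally bounded.*

*Proof.* Take a countable dense set of lower barriers, together with all rational upper barriers. Take also all macroscopic cylinders with rational data. By stationarity, the estimate of Definition 3.1 holds in probability for each of these barriers in each of these cylinders, with $P$ recentered at a point of the invariance lattice. Pass to a subsequence along which all these estimates hold almost surely.

Suppose that $\varphi$ touches $\underline u$ from below at $(y_0,s_0)$, and that $\partial_t\varphi<F(D^2\varphi)$ there. Our countable set then contains a lower barrier $(A,a)$ with $A<D^2\varphi$ and $a>\partial_t\varphi$. Let $\widetilde P$ be the polynomial with Hessian $A$ and time derivative $a$ that has the same value and spatial gradient as $\varphi$ at $(y_0,s_0)$. For $s\le s_0$ near that point,
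$$\underline u-\widetilde P\ge c\,(|y-y_0|^2+s_0-s).$$
So there are $\varepsilon>0$ and a small rational cylinder, containing $(y_0,s_0)$ in its interior just below its top, such that $\underline u\ge\widetilde P+3\varepsilon$ on its parabolic boundary.

On the corresponding discrete cylinder, $N^2\widetilde P(x/N,t/N^2)$ differs by $O(N)$ from the recentered $P$ plus an integer affine function. By Lemma 2.1 and the barrier estimate, $N^{-2}u_N\ge\widetilde P+\varepsilon$ throughout the cylinder for large $N$. This contradicts $\underline u(y_0,s_0)=\widetilde P(y_0,s_0)$.

Now suppose that $\varphi$ touches $\overline u$ from above, with $\partial_t\varphi>F(D^2\varphi+\varepsilon I)$ for some $\varepsilon>0$. Choose rational $A$ and $a$ with
$$D^2\varphi<A<D^2\varphi+\varepsilon I,\qquad F(D^2\varphi+\varepsilon I)<a<\partial_t\varphi .$$
If $a<1$, then $(A,a)$ is not a lower barrier, so it is an upper barrier by Proposition 3.2. If $a\ge1$, it is an upper barrier in any case. The previous argument with the inequalities reversed gives a contradiction. ∎

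**Lemma 4.3.** *Let $u$ be a bounded viscosity subsolution and $v$ a bounded viscosity supersolution in $\Omega\times(0,T)$, semicontinuous up to the boundary. If $u\le v$ on the parabolic boundary, then $u\le v$.*

*Proof.* Let $\tilde u=u+\varepsilon(|y|^2-C)-\varepsilon/(T-s)$, where $C=\sup_\Omega|y|^2$. Suppose that $\tilde u-v$ has a positive maximum. Double the space variable and apply the parabolic theorem on sums [CIL92, Theorem 8.3], whose hypothesis on time derivatives holds because $F$ is bounded. It gives a number $b$ and matrices $X\le Y$ with the following property. The pair $(b,X)$ is a limit of pairs $(\partial_t\varphi,D^2\varphi)$ for test functions touching $\tilde u$ from above, and $(b,Y)$ is such a limit for test functions touching $v$ from below. By semicontinuity,
$$b+\varepsilon/T^2\le F^+(X-2\varepsilon I)\le F(Y)\le b,$$
which is absurd. Hence $\tilde u\le v$. Let $\varepsilon\to0$. ∎

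*Proof of Theorem 1.1.* Work along a subsequence as in Lemma 4.2, on which the estimates of Lemmas 2.2(1) and 2.3(2) also hold almost surely. Then
$$g(y)\le\underline u(y,s)\le\overline u(y,s)\le g(y)+s .$$

It remains to check the lateral boundary. Fix $y_0\in\partial\Omega$ and $\varepsilon>0$. By convexity there is an affine function $\lambda$ with unit gradient such that $\lambda(y_0)=0$ and $\lambda\ge0$ on $\Omega$. Put
$$h(y)=g(y_0)+2\varepsilon+K|y-y_0|^2+K'\lambda(y)\big(\operatorname{diam}\Omega-\lambda(y)\big).$$
Choose $K$ so that $h\ge g+\varepsilon$ on $\overline\Omega$, and then $K'$ so that $\Delta h\le-\zeta-1$.

Let $\phi_N=\Delta_B^{-1}(\sigma-\zeta)$ for a box $B=B_{CN}$ containing $N\Omega$ and its boundary. The height $k_N=\lceil N^2h(\cdot/N)-\phi_N\rceil$ satisfies $\sigma+\Delta k_N\le2d-1$, so it is a static solution. Since $\phi_N=o(N^2)$, it lies above the initial and boundary values of $u_N$ for large $N$. By Lemma 2.1, $\overline u\le h$. Hence $\overline u(y_0,s)=g(y_0)$.

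Lemma 4.3 now gives $\overline u\le\underline u$. So the two coincide, and they equal a viscosity solution of (1.1), which is unique by the same lemma. Equality of $\overline u$ and $\underline u$ gives uniform convergence on compact sets. Since every sequence has such a subsequence, the convergence holds in probability. ∎

## 5. Asynchronous update

This section proves Theorem 1.2. If that theorem fails, then by monotonicity there are $A$ and $\varepsilon>0$ with
$$F(A-\varepsilon I)=F(A)=F(A+\varepsilon I)=a>0 .\tag{5.1}$$
We assume (5.1) and derive a contradiction.

### 5.1. Two solutions with the same speed

Let $T=\varepsilon N^2/2$. Let $u$ and $v$ be the solutions in $B_{2N}$ given by Theorem 1.1 for $g=\frac12y\cdot Ay$ and $g=\frac12y\cdot(A+\varepsilon I)y$, respectively.

**Lemma 5.1.** *Uniformly on $\overline B_N\times[0,T]$,*
$$u=\tfrac12x\cdot Ax+at+o(N^2),\qquad v=\tfrac12x\cdot(A+\varepsilon I)x+at+o(N^2).$$

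*Proof.* For either choice of $g$, the function $g+as$ is a viscosity solution lying above the boundary data. For $y_0\in[-1,1]^d$, the function $g+as-\frac\varepsilon2|y-y_0|^2$ is a viscosity solution lying below the boundary data for $s\le\varepsilon/2$. By Lemma 4.3, the limit equals $g(y_0)+as$ at $y_0$. ∎

Whenever such an approximation holds at a time $t\in[T/2,T]$, every site of $B_N$ has fired, so $\eta\ge0$ on $B_N$. Let $\chi$ be a smooth cutoff at scale $N$, equal to one on $B_{N/2}$ and supported in $B_N$. If the average of $|\sigma|$ over $B_N$ is at most $C$, which holds w.h.p., then
$$\sum_{x\in B_{N/2}}\eta^u(x,t)\le\sum\chi\sigma+\sum u\,\Delta\chi\le CN^d .\tag{5.2}$$
The same bound holds for $v$.

**Lemma 5.2.** *We have $a<1$.*

*Proof.* By (5.2) there is $K$ such that w.h.p., at every integer time in $[T/2,T]$, at least half the sites of $B_{N/2}$ hold at most $K$ chips. Given the past, such a site has probability at least $c$ of ringing $K+1$ times in the next unit of time while its neighbors stay silent. One of these rings is not a firing. So the mean number of firings per site per unit time is at most $1-c/2+o(1)$. By Lemma 5.1 it is at least $a-o(1)$. ∎

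### 5.2. Lifting a supporting plane

The next lemma is where the randomness of the clocks is used.

**Lemma 5.3.** *Let $u$ and $v$ be driven by the same clocks, let $\ell$ be an integer affine function, and put $h=v-u-\ell$. Let $S$ be a set of diameter at most $r$. Suppose that at the present time:*

- *$h=0$ on $S$ and $h\ge1$ on $\partial S$;*
- *every site of $S$ has fired in $u$, and $\eta^u\le K$ on $S$.*

*Then, with conditional probability at least $c(r,K,L)>0$, no site of $\partial S$ rings during the next $L$ units of time, and $h\ge1$ on $S$ at the end of that time.*

*Proof.* We exhibit a sequence of rings in $S$ whose length is bounded in terms of $r$ and $K$. The probability that the rings in $\overline S$ form exactly this sequence is then bounded below.

First ring the sites of $S$ that are unstable in $u$, one at a time, until none remains. This takes a bounded number of rings, and $h\ge0$ is preserved by Lemma 2.1.

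Let $S'$ be the set of sites of $S$ where $h$ is still zero. If it is nonempty, let $x\in S'$ be the site whose most recent firing in $u$ is earliest. Let $k$ be its number of neighbors in $S'$. Each of them has fired since, so $\eta^u(x)\ge k$. At the other $2d-k$ neighbors we have $h\ge1$. Hence
$$\eta^v(x)=\eta^u(x)+\Delta h(x)\ge2d .$$
Ring $x$. It fires in $v$ but not in $u$, so it leaves $S'$. Repeat until $S'$ is empty. ∎

### 5.3. Classifying slopes

Lemma 5.3 gives little where the piles are large. To handle large piles, we occasionally pause $u$.

Fix a small $\kappa>0$. We will choose an integer $L$, then $K$, then $\delta$. Divide time into *slots* of length $L$, and declare each slot independently to be a *pause* with probability $\delta$. The solution $v$ uses all rings, while $u$ ignores the rings in pauses.

Deleting the pauses leaves Poisson clocks. So Lemma 5.1 still applies to $u$, with $t$ replaced by $(1-\delta)t$, and so does (5.2). Hence $z=v-u$ satisfies
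$$z(x,t)=\tfrac\varepsilon2|x|^2+a\delta t+o(N^2)\qquad\text{on }\overline B_N\times[0,T].\tag{5.3}$$
Let $\mathcal G_t$ be the event that the average of $|\sigma|$ over $B_N$ is at most $C$, and that the approximations of $u$ and $v$ hold up to time $t$ with error at most $\alpha_NN^2$. Let $\alpha_N\to0$ so slowly that $\mathbb P(\mathcal G_T)\to1$.

For $p$ in $\Pi:=\{p\in\mathbb Z^d:\|p\|_\infty\le\varepsilon N/4\}$, define
$$h_p=z-p\cdot x,\qquad m_p=\min_{\overline B_N}h_p,\qquad S_p=\{x\in\overline B_N:h_p(x)\le m_p+L\}.$$
On $\mathcal G_t$, equation (5.3) shows that $S_p\subset B_{N/2}$. It also shows that on $\mathcal G_T$,
$$m_p(T)-m_p(T/2)=a\delta T/2+o(N^2),\tag{5.4}$$
uniformly in $p$. On $\mathcal G_T$ the function $m_p$ is nondecreasing in time. This follows from Lemma 2.1 outside pauses, and it is obvious during pauses.

Put $r=d(2L+5/\varepsilon)/\kappa$. Call a slope $p$

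- *narrow* if $S_p$ has $\ell^\infty$-diameter at most $r$;
- *heavy* if it is narrow and $\eta^v\ge2dL$ on $S_p$;
- *light* if it is narrow, not heavy, and $\eta^u\le K$ on $S_p$.

**Lemma 5.4.** *There is $K$, independent of $N$ and $\delta$, such that for large $N$ the following holds. On $\mathcal G_t$, with $t\in[T/2,T]$, all but a fraction $2\kappa$ of the slopes are heavy or light at time $t$.*

*Proof.* Let $x\in S_p$ and $y\in S_{p+e_i}$. Adding the inequalities
$$h_p(x)\le h_p(y)+L,\qquad h_{p+e_i}(y)\le h_{p+e_i}(x)+L$$
gives $x_i\le y_i+2L$. Now vary $p_i$ over its $n_0$ possible values, keeping the other coordinates fixed. The widths of the sets $S_p$ in direction $i$ add up to at most $2N+2Ln_0$. So the average width is at most $2L+5/\varepsilon$. By Markov's inequality, all but a fraction $\kappa$ of the slopes are narrow.

Suppose that $p$ is narrow but neither heavy nor light. Then $S_p$ contains a site $y$ with $\eta^v(y)<2dL$ that is within distance $r$ of a site of $B_{N/2}$ where $\eta^u>K$. By (5.2), there are at most $C(2r+1)^dN^d/K$ such sites $y$.

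We bound the number of slopes $p$ with $y\in S_p$. Each of them satisfies
$$z(y)-z(y-e_i)-L\le p_i\le z(y+e_i)-z(y)+L .$$
The numbers of choices for $p_1,\dots,p_d$ therefore add up to $\Delta z(y)+d(2L+1)$. This is at most $5dL$, since $\Delta z=\eta^v-\eta^u\le\eta^v$. So $y$ lies in $S_p$ for at most $(5dL)^d$ slopes. Since $|\Pi|\ge c(\varepsilon N)^d$, a large $K$ makes the fraction of these exceptional slopes at most $\kappa$. ∎

*Proof of Theorem 1.2.* Consider a slot inside $[T/2,T]$ starting at time $t$, and a slope $p$. We define a variable $G\in[0,L]$ such that, on $\mathcal G_T$, the minimum $m_p$ rises by at least $G$ during the slot. Put $G=0$ except in the following two cases, both of which require $\mathcal G_t$.

*Case 1: $p$ is heavy and the slot is a pause.* Each site of $S_p$ fires in $v$ at each of its first $L$ rings, while $u$ stands still. Outside $S_p$ we have $h_p>m_p+L$. So we may take
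$$G=\min\Big\{L,\ \min_{x\in S_p}\nu_x(\text{slot})\Big\}.$$
The size of $S_p$ is at most $(r+1)^d$, a polynomial in $L$. By a Chernoff bound, we can choose $L$ so large that the conditional mean of $G$ in this case is at least $(1-\kappa)L$.

*Case 2: $p$ is light and the slot is not a pause.* Apply Lemma 5.3 to $\ell=p\cdot x+m_p$, with $S$ the set where $h_p=m_p$. Let $G$ be the indicator of the event in that lemma. On this event and $\mathcal G_T$, Lemma 2.1 applied in $B_N\setminus\overline S$ shows that $h_p$ also stays at least $m_p(t)+1$ outside $S$. So $m_p$ rises by at least one. The conditional mean of $G$ in this case is at least $c_0=c(r,K,L)$.

Now choose $\delta>0$ so small that $(1-\delta)c_0\ge\delta L$. Whether a slot is a pause is independent of the past. So for every heavy or light slope, the mean of $G$ given the past is at least $(1-\kappa)\delta L$.

Sum over the slots, average over $p\in\Pi$, and take expectations. By Lemma 5.4, the result is at least
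$$(1-2\kappa)(1-\kappa)\,\delta T/2-o(N^2).$$
On $\mathcal G_T$, the sum of $G$ over the slots is bounded by (5.4). Off $\mathcal G_T$ it is at most $T$. Hence $a\ge(1-2\kappa)(1-\kappa)$. Since $\kappa$ is arbitrary, $a\ge1$. This contradicts Lemma 5.2. ∎

## 6. Equidistributed backgrounds

Here we verify the examples of §1.4 and prove Theorems 1.3 and 1.4.

### 6.1. Examples

**Example 6.1 (Random phases).** Let $\sigma=\lfloor\zeta+\frac12+\Delta\beta\rfloor$. This field is bounded and finitely dependent. It has mean $\zeta$, because the fractional part of $\Delta\beta(x)$ is uniform.

Given $\eta\in\mathbb Z^B$, let $y=\Delta_B^{-1}\eta$, extended by zero. Replacing $\beta$ by the fractional part of $\beta+y$ preserves the law of $\beta$. It shifts the class of $\sigma|_B$ by $\eta$. So that class is uniform.

On a torus the same argument works for every $\eta$ with sum zero. So the random phase configuration on $\mathbb Z_n^d$ has uniform image in the sandpile group. Its density tends to $\zeta$ by the law of large numbers.

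**Example 6.2 (Independent chips).** As in [HJL19], the characters of $\mathbb Z^B/\Delta_B\mathbb Z^B$ are the functions $\omega:B\to\mathbb R/\mathbb Z$ with $\Delta_B\omega=0$ modulo one. Let $\sigma$ be i.i.d., with characteristic function vanishing for $\frac1{4d}\le|t|\le\frac12$.

If $\mathbb Ee^{2\pi i\,\omega\cdot\sigma}\ne0$, then $\omega$ has a real representative with $|\omega|<\frac1{4d}$ everywhere. The integer vector $\Delta_B\omega$ then has all entries smaller than one in absolute value. So $\Delta_B\omega=0$, and hence $\omega=0$. Thus $\sigma$ is equidistributed.

By Poisson summation, one such law with mean $\zeta$ satisfying (H) is
$$\mathbb P(\sigma(0)=k)\ \propto\ \left(\frac{\sin\big(\pi(k-\zeta)/(4dj)\big)}{k-\zeta}\right)^{2j},\qquad j=d+1 .$$

### 6.2. The nonlinear diffusion

*Proof of Theorem 1.3.* Let $\sigma$ and $\sigma'$ be equidistributed with means $\zeta$ and $\zeta'$, and suppose that $\zeta+\operatorname{tr}A=\zeta'+\operatorname{tr}A'$. Put $q(x)=\frac12x\cdot(A'-A)x$.

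By equidistribution, we can couple $\sigma$ and $\sigma'$ so that there is an integer function $z$ on $\overline B_N$ with
$$z=\lfloor q\rfloor\ \text{ on }\partial B_N,\qquad\sigma'+\Delta z=\sigma\ \text{ on }B_N .$$
Then $\Delta(z-q)=(\sigma-\zeta)-(\sigma'-\zeta')$ on $B_N$. By Lemma 2.3(2), $z=q+o(N^2)$ uniformly.

Use the same clocks for both backgrounds. If $u$ is a solution for $\sigma$, then $u+z$ is a solution for $\sigma'$. By Lemma 2.1, the pair $(A,a)$ is a lower barrier for $\sigma$ if and only if $(A',a)$ is a lower barrier for $\sigma'$. Applying this with $A$ and $A'$ shifted by a common matrix, we obtain $F_\sigma(A)=F_{\sigma'}(A')$.

Define $f(\rho)=F_{\sigma^0}(\rho I/d)$, where $\sigma^0$ is the random phase background of mean zero. This function is nondecreasing and left-continuous, because $F_{\sigma^0}$ is nondecreasing and lower semicontinuous. ∎

### 6.3. The torus

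On a torus, start from $u=0$. The chip configuration stays in a finite set, so $\max u-\min u$ stays bounded. By Lemma 2.1 and the subadditive ergodic theorem, the firing rate exists and is a deterministic function of $\sigma$. By Lemma 2.1 again, it is nondecreasing in $\sigma$, and it is unchanged by adding an element of $\Delta\mathbb Z^V$.

**Lemma 6.3.** *For each update rule there are $c,C>0$, independent of $n$ and $\sigma$, such that the firing rate lies between $c$ and $C$ times the parallel firing rate.*

*Proof.* Let $u^k$ be the height after $k$ parallel steps. Give each site two counters $k^+$ and $k^-$, initially zero. When $x$ rings, set $k^+(x)$ to one plus the maximum of $k^+$ over $x$ and its neighbors. Update $k^-(x)$ in the same way with the minimum. The update of $u(x)$ is monotone in the heights, so by induction
$$u^{k^-(x)}(x)\le u(x,t)\le u^{k^+(x)}(x).$$
It remains to show that $ct\le k^-\le k^+\le Ct$ for large $t$. This is clear for sequential update.

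For Poisson clocks, $k^+(x)\ge k$ requires $k$ successive rings along one of at most $(2d+1)^k$ paths. This has probability at most $(2d+1)^kt^k/k!$. Likewise, $k^-(x)<k$ requires $k$ successive backward waiting times along one of these paths to add up to more than $t$. This has probability at most $(4d+2)^ke^{-t/2}$. The Borel–Cantelli lemma finishes the proof. ∎

*Proof of Theorem 1.4.* First let $\sigma_n$ be the random phase configuration of mean $\rho$. Lift it periodically to $\mathbb Z^d$, and take $N=n$. The proof of Lemma 4.2 uses only the law of the background and clocks in small macroscopic cylinders. So it applies here, with $F(A)=f(\rho+\operatorname{tr}A)$.

The limits $\overline u$ and $\underline u$ are periodic in space and vanish at time zero. Testing with functions of time alone gives
$$f(\rho)\,s\le\underline u(y,s)\le\overline u(y,s)\le f(\rho+)\,s .$$
Let $M^+$ and $M^-$ be the maximum and minimum of $n^{-2}u(\cdot,n^2)$. Then $f(\rho)-o(1)\le M^-\le M^+\le f(\rho+)+o(1)$ in probability. Both variables are uniformly integrable, being bounded by $n^{-2}$ times the largest number of rings.

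Apply Lemma 2.1 on successive time blocks of length $n^2$. It shows that the firing rate lies between $\mathbb E[M^-\mid\sigma_n]$ and $\mathbb E[M^+\mid\sigma_n]$. So the rate lies between $f(\rho)-o(1)$ and $f(\rho+)+o(1)$ in probability.

Now let $\sigma_n$ be general. Couple it to random phase configurations $\sigma_n^\pm$ of means $\zeta\pm\varepsilon$ that have the same image in the sandpile group. Modulo $\Delta\mathbb Z^V$, the three configurations differ only at the origin, by the differences of their total numbers of chips. So w.h.p. the firing rate of $\sigma_n$ lies between those of $\sigma_n^-$ and $\sigma_n^+$. Letting $\varepsilon\to0$ proves the convergence.

We turn to the three numbered statements. It suffices to prove the equalities and inequalities in parts 1 and 2 at continuity points, since $f$ is left-continuous.

A nonnegative configuration on a finite connected graph $(V,E)$ with fewer than $|E|$ chips halts [BLS91]. A game that does not halt eventually becomes nonnegative, since every vertex fires. So $f=0$ below density $d$.

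A configuration with more than $2|E|-|V|$ chips never halts. By [WL26, Theorem 1.2], a nonnegative configuration on a finite connected simple graph with strictly between $2|E|-|V|$ and $2|E|$ chips has parallel firing rate $1/2$. This proves part 2.

Part 1 now follows from Lemma 6.3. Part 3 is Theorem 1.2, applied to an equidistributed background. ∎

## 7. Concluding remarks

We end with three problems that our methods leave open.

### 7.1. Continuity

Theorem 1.4 excludes stairs under asynchronous update, but it does not exclude jumps. Theorem 1.1 holds whether or not jumps occur.

**Question 7.1.** Is the asynchronous firing rate $f$ continuous?

### 7.2. Poisson backgrounds

For a Poisson background, Theorem 1.2 shows that the speed responds strictly to added curvature. The coupling of §6.2, which trades curvature for density, is not available in that case.

**Question 7.2.** Is the asynchronous firing rate of a Poisson configuration on a large torus strictly increasing in the Poisson intensity, wherever it is positive?

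### 7.3. Other abelian networks

Our proofs use comparison, invariance under integer affine functions, and a burning test. Each has a counterpart for the critical networks of [CL22].

**Question 7.3.** Do Theorems 1.1 and 1.2 extend to every periodic, locally irreducible, strongly connected critical network on $\mathbb Z^d$ with zero drift?
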